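# Asymptotic completeness for the radial Zakharov system in space dimension 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every solution of the Zakharov system in space dimension 2 with radial Schwartz data and mass below that of the ground state converges in the energy norm to a solution of the free Schrödinger and wave equations. The energy and the wave field may be arbitrarily large, and the mass threshold is sharp. The main obstruction is the possible trapping of mass in the sound front. We exclude it by an inequality which applies to masses below 4π, a range which contains all masses below the ground state.

AMS Classification: 35P25, 35B40, 35Q55.
Key words: Zakharov system, asymptotic completeness, ground state.

## 1. Introduction

Our subject is the large time behaviour of the Zakharov system [26] in space dimension 2,
$$i\partial_tu+\Delta u=nu,\qquad \partial_tn+\operatorname{div}w=0,\qquad \partial_tw+\nabla(n+|u|^2)=0. \tag{1.1}$$
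Here $u$ is the complex amplitude of the electric field, and $n,w$ are the ion density fluctuation and velocity, so that $\Box n=\Delta|u|^2$. The mass $\|u\|_2^2$ and the energy $\int|\nabla u|^2+n|u|^2+(n^2+|w|^2)/2$ are conserved. Let $Q$ be the positive radial solution of $\Delta Q+Q^3=Q$. The sharp Gagliardo–Nirenberg inequality [24] reads
$$\|v\|_4^4\le 2\|Q\|_2^{-2}\|v\|_2^2\|\nabla|v|\|_2^2 . \tag{1.2}$$
Smooth solutions with $\|u\|_2<\|Q\|_2$ are therefore bounded in $H^1\oplus L^2\oplus L^2$, and they are global [1].

In dimension 3, wave operators were constructed in [20], [22], [9]. Scattering is known for small data which are radial [11], angularly regular [10] or localized [13], and for radial data below the ground state [12]. In dimension 4 it is known below the ground state [3].

Much less is known in dimension 2, where free waves decay only as $t^{-1/2}$. Ginibre and Velo [9] constructed wave operators for small Schrödinger data and vanishing asymptotic wave field. Candy and Nakanishi [3] list scattering as open even for small data, in any function space. Small data scattering has been obtained for the Klein–Gordon–Zakharov system [7]. In the opposite direction, radial solutions of (1.1) with negative energy blow up [18].

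We treat radial data of any energy, up to the sharp mass threshold. The difficulty is that a cylindrical sound front is a potential well of depth $t^{-1/2}$. It can bind the Schrödinger wave, which in turn reinforces it. The proof has four steps.

<u>Step 1.</u> We obtain a weak power decay of $Du$, where $D=\nabla-ix/2t$. We use an analogue of the pseudoconformal law [8], built from virial identities as in [19], [12]. This law has the wrong sign outside the sound cone, where we use causality instead.

<u>Step 2.</u> We prove that $u$ scatters away from the front. Near the origin we compare $u$ with a solution of the cubic Schrödinger equation and apply [15].

<u>Step 3.</u> The mass left in the front is carried by a solution of a one dimensional equation whose energy tends to zero. A Hilbert–Schmidt estimate and the isoperimetric inequality rule this out for masses below $4\pi$. Testing (1.2) on a Gaussian gives $\|Q\|_2^2\le4\pi$.

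<u>Step 4.</u> We prove that the wave field scatters.

We use the following notation. The norm $\|\cdot\|_p$ is in space, with measure $dx$ for functions on $\mathbb R^2$ and $dr$ or $ds$ for the reduced functions of Section 2. The norms $L^p$ and $L^pL^q=L^p_tL^q$ are in space time. We write $J=[T,2T]$ with $T$ large. The constant $c>0$ may change from line to line, and $T^{0+}$ denotes an arbitrarily small power. Constants may depend on the solution. A *free wave* is a finite energy solution of the last two equations of (1.1) with $u=0$.

**Proposition 1.1.** *Let $u(0)$, $n(0)$ and the vector field $w(0)$ be radial and of Schwartz class, with $\|u(0)\|_2<\|Q\|_2$. Then $u\in L^4(\mathbb R^{1+2})$, and there exist $u_\pm\in H^1$ and free waves $(n_\pm,w_\pm)$ such that*
$$\|u(t)-e^{it\Delta}u_\pm\|_{H^1}+\|n(t)-n_\pm(t)\|_2+\|w(t)-w_\pm(t)\|_2\to0\qquad(t\to\pm\infty).$$

**Remark 1.1.** The threshold is sharp, because of the solution $(e^{it}Q,-Q^2,0)$. We obtain no rate of convergence, and we make no claim for nonradial or merely finite energy data.

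By time reversal it suffices to consider $t\to+\infty$.

## 2. Reduction to one dimension and linear estimates

In this section we collect the tools. By Theorem 1 of [5], all Sobolev norms of an energy bounded solution with Schwartz data grow at most polynomially.

We identify radial vector fields with their radial component and set
$$\rho=|u|^2,\quad\psi=r^{1/2}u,\quad\sigma=|\psi|^2,\quad V_\pm=\tfrac12(n\pm w),\quad a_\pm=r^{1/2}V_\pm,\quad L_\pm=\partial_t\pm\partial_r .$$
The radial Sobolev inequality gives $\sigma\lesssim1$. Moreover
$$\int\sigma\,dr=\|u\|_2^2/2\pi<2, \tag{2.1}$$
$$i\psi_t+\psi_{rr}=\Big(V_++V_--\frac1{4r^2}\Big)\psi,\qquad L_\pm a_\pm=\pm\Big(\frac{a_\mp}{2r}-\frac{r^{1/2}\rho_r}2\Big). \tag{2.2}$$
Define decaying potentials by $w=\nabla\Theta$ and $n=-\operatorname{div}W$, so that $\Theta_t=-n-\rho$ and $W_t=w$. Then $f_\pm=r^{1/2}(\Theta\mp W)/2$ satisfy
$$L_\pm f_\pm=\pm\frac{f_\mp}{2r}-\frac\sigma{2r^{1/2}},\qquad\partial_rf_\pm=\pm a_\pm+\frac{f_\mp}{2r}. \tag{2.3}$$
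The homogeneous systems for $a_\pm$ and $f_\pm$ coincide and are unitary in $L^2(dr)$.

The homogeneous solution $f^0$ with the data of $f$ is initially $O(\langle r\rangle^{-1/2})$. Its norm in $L^2(r\le t^2)$ is thus $O(\log t)$. The Duhamel part of $(\Theta,W)$ has norm $O(tk)$ on frequencies below $k$ and $O(1/k)$ above $k$. Hence
$$\|f_\pm(t)\|_{L^2(r\le t^2)}\lesssim t^{1/2},\qquad|f_\pm|\lesssim t^{1/4}\quad\text{for }t^{1/2}\lesssim r\le t^2 . \tag{2.4}$$

For weights $Z(r)$ and $\Lambda(r)$ we have
$$\frac d{dt}\int Z(\operatorname{Im}\bar uu_r+nw)\,dx=\int Z'(2|u_r|^2+w^2)+\Big(Z'+\frac Zr\Big)\Big(n\rho+\frac{n^2-w^2}2\Big)-\frac\rho2\Delta\Big(Z'+\frac Zr\Big), \tag{2.5}$$
$$\frac d{dt}\int\Lambda Ww\,dx=\int\Lambda(w^2-n^2-n\rho)+\Lambda'W(n+\rho). \tag{2.6}$$
Take $Z=r(R^2+r^2)^{-1/2}$ and $\Lambda=Z/2r$. Then $\int\Lambda'Wn\,dx=\pi\int(\Lambda'/r)'(rW)^2dr\ge0$. The sum of the two right hand sides is therefore at least
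$$\int Z'\Big(2|u_r|^2+\frac{n^2+w^2}2\Big)-C\int\frac{(|n|+|W|/r)\rho}{R+r}-C\int\frac\rho{(R+r)^3}. \tag{2.7}$$
Hardy's inequality bounds $W/r$ by $n$ in $L^2$ on every centred disc. In particular, radial free waves of unit energy satisfy
$$\iint_{r\le R}(a_+^2+a_-^2)\,dr\,dt\lesssim R. \tag{2.8}$$

We next consider the equation on the line
$$i\chi_t+\chi_{rr}=V\chi+e,\qquad V\text{ real},\quad t\in I. \tag{2.9}$$
The first lemma is a variant of the bilinear virial estimate of [21].

**Lemma 2.1.** *Let $\chi\in C(I,H^1)$ solve (2.9). Put $p=|\chi|^2$, $j=\operatorname{Im}\bar\chi\chi_r$, $m=\sup_t\|\chi\|_2^2$ and $\Gamma(t)=\|\chi\|_\infty^2+\sup_r|\int_{-\infty}^rj|$, so that $\Gamma\lesssim\|\chi\|_2\|\chi_r\|_2$. Then*
$$\|p_r\|_{L^2}^2\lesssim m^2\|V\|_{L^2}^2+m\sup\Gamma+\iint(m|\chi_r|+\Gamma|\chi|)|e| .$$
*Let $\omega(r)\ge0$ be monotone, with $|\partial^k(\omega^2)|\lesssim\ell^{-k}$ for $0\le k\le3$. Then the estimate holds with $\omega p_r$ and $\omega V$ in place of $p_r$ and $V$, after adding to the right hand side*
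$$\ell^{-3}m^2|I|+\ell^{-2}\|p\|_{L^2}^2+\ell^{-1}m\iint(|V|p+|\chi e|).$$

**Proof.** By reflection we may assume $\omega$ nondecreasing. Let $M=\int_{-\infty}^rp$. We have
$$p_t+2j_r=2\operatorname{Im}\bar\chi e,\qquad j_t+\partial_r(2|\chi_r|^2-p_{rr}/2)=-pV_r+\operatorname{Re}(e\bar\chi_r-\bar\chi e_r). \tag{2.10}$$
Apart from the terms containing $e$, the time derivative of $\int\omega^2Mj$ equals
$$\int\omega^2p_r^2+2(\omega^2)'M|\chi_r|^2-(\omega^2)''p^2-\tfrac12(\omega^2)'''Mp+V\partial_r(\omega^2Mp).$$
The second term is nonnegative. The inequality $\int p^4\lesssim m^2\int p_r^2$ holds on every half line, so $\|\omega p^2\|_2\lesssim m\|\omega p_r\|_2$. The lemma follows by integration in time. ∎

We apply this to $\psi$ cut off to $r\gtrsim R\ge1$, with $|I|\lesssim R$. Using also Nash's inequality and (2.2), we obtain on $I\times\{r\ge R\}$
$$\|\sigma_r\|_{L^2}\lesssim1,\qquad\|\sigma\|_{L^2}\lesssim|I|^{1/3},\qquad\|L_\pm a_\pm\|_{L^2}\lesssim R^{-1/2}. \tag{2.11}$$

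We call the lines $r=s\pm t$ the $\pm$ rays. For a given region, $a_\pm^*(s)$ is the supremum of $|a_\pm|$ on the $\pm$ ray, and
$$S_\pm(g)^2=\sup_s\int|g(t,s\pm t)|^2dt .$$
Cut the time axis into intervals of length $\tau\le R/4$ and average over translations of the partition. On any region contained in $I\times\{r\ge R\}$ this gives
$$\|V_\pm g\|_{L^2}^2\lesssim R^{-1}\big(\|a_\pm\|_{L^\infty L^2}^2+\tau^{-1}\|a_\pm\|_{L^2}^2+\tau\|L_\pm a_\pm\|_{L^2}^2\big)S_\pm(g)^2 . \tag{2.12}$$
The norms of $a_\pm$ are taken on the region widened by $O(\tau)$. The norm $S_\pm(g)$ is needed only on time intervals of length $\tau$.

We say that a real potential $V=V_++V_-$ has *size* $\nu$ if $\|V_\pm g\|_{L^1L^2}\le\nu S_\pm(g)$ for all $g$. By (2.11) and (2.12), $n$ has size $O(1)$ on $I\times\{r\ge R\}$ when $|I|\lesssim R$.

We let $P^\pm$ be smooth Fourier cutoffs to small neighbourhoods of $\xi=\pm1/2$, equal to 1 near these points. Finally we put
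$$|||F|||=\sup\Big\{\iint|Fg|:S_+(g)+S_-(g)\le1\Big\}.$$

**Lemma 2.2.** *In (1) and (2), let $\chi$ solve (2.9) with $V$ of size $\nu\lesssim1$.*

*(1) $S_\pm((1-P^\pm)\chi)\lesssim\|\chi\|_{L^\infty L^2}+\|e\|_{L^1L^2}$.*

*(2) If $e=0$ and $P^+\chi$ vanishes at some time, then $\|P^+\chi\|^2_{L^\infty L^2}\lesssim\nu\|\chi\|_2^2$.*

*(3) Let $i\chi_t+\chi_{rr}=F$ with zero initial data. Then $\|\min_\pm|\xi\mp\frac12|^{1/2}\hat\chi(t)\|_2\lesssim|||F|||$. For cutoffs $P_\lambda$ to $|\xi|\sim\lambda\ge2$, we have $S_\pm(P_\lambda\chi)\lesssim\lambda^{-1}|||F|||$.*

**Proof.** Let $ig_t+g_{rr}=G$ on $[t_1,t_2]$, with the spectrum of $g$ on one side of $\pm1/2$ and at distance comparable to $\lambda$ from it. Let $\omega$ be the primitive, vanishing at $-\infty$, of $\lambda k(\lambda(r\mp t-s))^2$. Here $k$ is a real Schwartz function with $k(0)=1$ and small Fourier support. Differentiating $\int\omega|g|^2$ and using the Plancherel and Bernstein inequalities, we obtain
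$$\lambda\int_{t_1}^{t_2}|g(t,s\pm t)|^2dt\lesssim\|g(t_1)\|_2^2+\|g(t_2)\|_2^2+\Big|\operatorname{Im}\iint\omega\bar gG\Big| . \tag{2.13}$$

For (1), normalize the right hand side to 1 and take $g=P\chi$. The potential contributes $\operatorname{Im}\int\langle V\chi,P\omega P\chi\rangle\,dt$. If the support of $P$ avoids both points $\pm1/2$, this is $O(S_+(P\chi)+S_-(P\chi))$. Thus $S_\pm(P\chi)\lesssim\lambda^{-1/2}$, which is summable over high frequencies.

It remains to treat $P=P^\mp$. The term containing $V_\pm$ is $O(S_\pm(P^\mp\chi))$. In the term containing $V_\mp$ we may replace $P\omega P$ by $P\omega P-\omega$, since $V_\mp$ is real. This operator annihilates frequencies near $\mp1/2$, so that term is $O(1+S_\mp(P^\pm\chi))$. Hence $X=S_+(P^-\chi)+S_-(P^+\chi)$ satisfies $X^2\lesssim1+X$, which proves (1).

Part (2) follows from (1) and
$$\partial_t\|P^+\chi\|_2^2=2\operatorname{Im}\langle V_-\chi,(P^+)^2\chi\rangle-2\operatorname{Im}\langle V_+\chi,(1-(P^+)^2)\chi\rangle .$$
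The first estimate in (3) is dual to the smoothing estimate $S_\pm(e^{it\partial_r^2}g)\lesssim\||\xi\mp\frac12|^{-1/2}\hat g\|_2$ of [14]. The second then follows from (2.13). ∎

## 3. A first decay estimate

In this section we perform Step 1. We begin with the exterior of the sound cone.

**Lemma 3.1.** *There is $\kappa>0$ such that $\|a_\pm(T)\|_{L^2(r\ge T+5T^{1-\kappa})}\lesssim T^{-1/5}$.*

**Proof.** Let $\delta=T^{-\kappa}$, $\ell=T^{1/10}$ and $x=r-(1+\delta)t$, with $0\le t\le T$. By averaging, choose $S\in[\delta T,2\delta T]$ so that the layer $\mathcal L=\{S\le x\le S+2\ell\}$ satisfies
$$\iint_{\mathcal L}|\psi|^2+|\psi_r|^2+a_+^2+a_-^2\lesssim\ell/\delta . \tag{3.1}$$
Let $\Omega=\{x\ge S+2\ell\}$. Backward rays starting in $\Omega$ stay in $\Omega$.

Put $t_0=0$ and $t_k=t_{k-1}+\tau(S+t_{k-1})$, stopping at $T$, where $\tau$ is a small constant. There are $O(\log(1/\delta))$ steps. Let $X_k=\sum_\pm\|a_\pm^*\|_2$, taken on $\Omega\cap\{t\le t_k\}$, and let
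$$Y=Y_k=T^{-2/9}+\tau^{1/2}\sum_{1\le j\le k}X_j .$$
By continuity in the final time, we may assume $Y\le T^{-1/5}$, provided we improve this bound. On $[0,t_k]$, the restriction to $\Omega$ of $V=n-1/4r^2$ has size $O(Y)$ and $L^2$ norm $O(Y)$.

*Decomposition.* Let $\zeta(x)$ be smooth, equal to 0 for $x\le S$ and to 1 for $x\ge S+\ell$. Solve
$$i\chi_t+\chi_{rr}=F:=\zeta V\psi,\qquad\chi(0)=0 .$$
Cut $\psi$ off smoothly in $r\le S$ and put $\psi^0=\psi-\chi$. The data of $\psi^0$ are $O(T^{-\infty})$, and its source is supported in $x\le S+\ell$. Only group velocities above $1+\delta$ can leave that region. By nonstationary phase, the part of $\psi^0$ with frequencies $\xi\le1/2+\delta/4$ is $O(T^{-\infty})$ in $x\ge S+3\ell/2$.

We apply (2.13) on a segment of a $\pm$ ray in $x\ge S+3\ell/2$, where the source term is negligible. Let $P_\lambda^\pm$ be dyadic cutoffs to $\xi\mp1/2\sim\lambda$, with $\lambda\gtrsim\delta$ for the sign $+$ and $\lambda\gtrsim1$ for the sign $-$. Then
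$$\sum_\lambda\lambda\int|P_\lambda^\pm\psi^0|^2dt\lesssim1+\|\psi^0\|^2_{L^\infty L^2}\lesssim1, \tag{3.2}$$
as long as $\|\chi\|_2\le1$, which (3.3) below confirms. In particular $S_+(\psi^0)\lesssim\delta^{-1/2}$ and $S_-(\psi^0)\lesssim1$ in that region.

*Estimates of $\chi$.* The function $\chi$ solves (2.9) with potential $1_\Omega V$ and with $e=1_\Omega V\psi^0+1_{\mathcal L}F$. By (3.1) and (2.11), $1_{\mathcal L}F$ is $O(\delta^{-C}T^{-2/5})$ both in $L^1L^2$ and in the norm $|||\cdot|||$. Therefore
$$\|\chi\|_2+\|e\|_{L^1L^2}\lesssim\delta^{-1/2}Y,\qquad|||e|||+|||F|||\lesssim Y. \tag{3.3}$$
We claim that, with no loss in $\delta$,
$$\||\xi-1/2|^{1/2}\hat\chi(t)\|_2\lesssim Y. \tag{3.4}$$
By Lemma 2.2(3), only $P^-\chi$ needs to be estimated. We test against a homogeneous solution $g$ with potential $1_\Omega V$ and $g(t)=P^-g_0$, where $\|g_0\|_2=1$. The terms $V_-\psi^0g$ and $V_+\psi^0(1-P^+)g$ and the layer contribute $O(Y)$. By Lemma 2.2(2), the term $V_+\psi^0P^+g$ contributes $O(\delta^{-1/2}Y^{3/2})$. This proves (3.4).

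Frequencies of $\chi$ above $T^C$ are negligible, by the polynomial Sobolev bounds. Summing Lemma 2.2(3) over the other frequencies, we find
$$\Gamma+\iint|\chi_re|\lesssim\delta^{-1}Y^2\log^2T .$$
In estimating $\int^rj$, one integrates by parts to put the derivative on the lower frequency. Lemma 2.1 now gives
$$\|\partial_r|\chi|^2\|_{L^2}\lesssim\delta^{-1}Y^2\log T. \tag{3.5}$$

*Generation of sound.* We integrate (2.2) along rays, starting at $t_{k-1}$. It suffices to do so up to the times of a grid of mesh $T^{1/2}$. Indeed, by (2.11), the variation between grid times contributes $O(\delta^{-C}T^{-1/4})$ to $X_k$.

The term $a_\mp/2r$ contributes $O(\tau X_k)$. The term $\sigma r^{-3/2}$ is negligible. In $\sigma_r$ we write $\sigma=|\chi|^2+\operatorname{Re}\psi^0\overline{\psi^1}$ with $\psi^1=\psi^0+2\chi$, and use (3.5) for the first term. For the second we use a normal form. Put
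$$\mathcal R(t,s,y)=e^{\mp iy}\psi^0(t,s\pm t+y)\,\overline{\psi^1}(t,s\pm t-y).$$
On $\Omega$, for $|y|\le\ell/10$, we have
$$\mathcal R_t=i\mathcal R_{sy}+2ie^{\mp iy}\psi^0\bar F .$$
Thus in $\int r^{-1/2}\mathcal R_s(t,s,0)\,dt$ we may replace 0 by $y$. The price is an integral term and boundary terms, each of norm $O(|y|\delta^{-C}T^{-1/2})$ in $L^2_s$. Square summing the boundary terms over the grid gives $O(|y|\delta^{-C}T^{-1/4})$.

We average in $y$ against a Schwartz function of integral 1 and scale $1/\delta$, with spectrum in $[-\delta/100,\delta/100]$. This leaves only pairs of frequencies with $|\xi+\eta\mp1|\le\delta/100$. Hence $P_\lambda^\pm\psi^0$ is paired with frequencies $\eta\mp1/2\sim-\lambda$, at which $\psi^1=2\chi$ up to negligible errors. The derivative $\partial_s$ gives a factor $\lambda$. By Cauchy–Schwarz in $(t,\lambda)$, (3.2) and (3.4), the contribution to $X_k$ is $O(\tau^{1/2}Y_k)$.

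For small $\kappa$ we have shown that
$$X_k\le X_{k-1}+C\tau^{1/2}Y_k+T^{-2/9},\qquad X_0=O(T^{-\infty}),$$
with $C$ independent of $\delta$ and $\tau$. Fixing $\tau$ small, we obtain $Y_k\le C^kT^{-2/9}\lesssim\delta^{-C}T^{-2/9}$. For small $\kappa$ this is $o(T^{-1/5})$. ∎

**Proposition 3.1.** *For some $c>0$,*
$$\|Du(t)\|_2^2+\int\big(a_-^2+|1-r/t|\,a_+^2\big)dr\lesssim t^{-c}. \tag{3.6}$$

**Proof.** Since $\|xu\|_2\lesssim1+t$, Lemma 2.1 gives $\|\sigma_r\|_{L^2}\lesssim t/R$ on $[0,t]\times\{r\ge R/2\}$ for $R\ge4t$. Hence $\|a_\pm(t)\|_{L^2(r\ge R)}\lesssim t/R$ by (2.2). Together with Lemma 3.1, this gives
$$\int(r/t-1)_+(a_+^2+a_-^2)\,dr\lesssim t^{-c}. \tag{3.7}$$
Let $\Lambda(r/t)$ equal $\varepsilon$ on $[0,\varepsilon/2]$, increase to $1/2$ on $[\varepsilon/2,\varepsilon]$, equal $1/2$ on $[\varepsilon,2]$, and vanish beyond 3. Put
$$\mathcal E=\|Du\|_2^2+\int n\rho+\frac{n^2+w^2}2-\frac rtnw-\frac1t\Lambda Ww .$$
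We use energy conservation, (2.5) with $Z=r$, (2.6) and (2.4). They give $t\mathcal E'=-\mathcal D+O(t^{-1/2})$, where
$$\mathcal D=2\|Du\|_2^2+\int(2-\Lambda)n\rho+(1-\Lambda)n^2+\Lambda w^2-\frac rtnw .$$
The integral of $|n|\rho$ over $r\ge\varepsilon t/2$ is $O(t^{-1/2})$. In the remaining region we absorb $n\rho$, for small $\varepsilon$, using (1.2), $|\nabla|u||\le|Du|$ and $\|u\|_2<\|Q\|_2$. Finally,
$$\tfrac12(n^2+w^2)-(r/t)nw=(1-r/t)V_+^2+(1+r/t)V_-^2 .$$
By (3.7), both $\mathcal E$ and $\mathcal D$ are therefore comparable to the left hand side of (3.6), up to $O(t^{-c})$. Thus $t\mathcal E'\le-c\mathcal E+Ct^{-c}$, which proves (3.6). ∎

## 4. Scattering away from the sound front

We now perform Step 2. Put $U(t,y)=te^{-it|y|^2/4}u(t,ty)$. Convergence of $U(t)$ in $L^2$ is equivalent to convergence of $e^{-it\Delta}u(t)$.

For Lipschitz $\zeta$ we have $|\partial_t\|\zeta U\|_2|\lesssim\|\nabla\zeta\|_\infty\|Du\|_2/t$. By (3.6), the family $\langle y\rangle U(t)$ is therefore tight in $L^2$, and the following limit exists:
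$$m_0=\lim_{\varepsilon\to0}\lim_{t\to\infty}\int\zeta\Big(\frac{r-t}{\varepsilon t}\Big)^2\sigma\,dr .$$
Here $\zeta$ is a bump function equal to 1 near 0. By (2.1), $m_0<2$.

**Proposition 4.1.** *For every $\varepsilon>0$, $U(t)$ converges in $L^2(||y|-1|\ge\varepsilon)$. Moreover $u\in L^4([0,\infty)\times\mathbb R^2)$, and*
$$\int_J\int_{|x|\le R}|Du|^2+n^2+w^2\lesssim RT^{-c}\qquad(T^{1/2}\le R\le T/2). \tag{4.1}$$

**Proof.** First let $\zeta\in C_c^\infty((0,\infty)\setminus\{1\})$. By (3.6) and (2.12), the function $\zeta(r/t)\psi$ solves (2.9) on $J$ with a potential of size $O(T^{-c})$ and with $\|e\|_{L^1L^2}\lesssim T^{-c}$. We test it against free solutions with frequencies away from $\pm1/2$. Lemma 2.2(1) shows that this part of $e^{-it\partial_r^2}(\zeta\psi)$ converges in norm. Its part near $\pm1/2$ tends to zero, since $Du\to0$. Hence $\zeta U$ converges. Also (2.11) gives
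$$\|u\|^4_{L^4(J\times\{r\gtrsim T\})}\lesssim T^{-1/3}. \tag{4.2}$$

It remains to treat a neighbourhood of $y=0$. Let $\zeta(r/t)$ be a cutoff to a small such neighbourhood. Let $\Pi_0$ and $\Pi$ be radial Fourier cutoffs supported in $|\xi|\le1/50$ and $|\xi|\le1/8$, and equal to 1 on the discs of half these radii. Put
$$g=\zeta e^{-i\Theta}u,\qquad v=\Pi g,\qquad z=(1-\Pi_0)g .$$
Then
$$ig_t+\Delta g+\rho g=-i\operatorname{div}(wg)-ie^{-i\Theta}w\cdot\nabla(\zeta u)+e^{-i\Theta}(2\nabla\zeta\cdot Du+u\Delta\zeta). \tag{4.3}$$
The gradient of $e^{-ir^2/4t}g$ is $O(t^{-c})$ in $L^2+L^{3/2}$, and $r/2t$ is small on the support of $g$. Hence there is a small $c_0>0$ such that
$$\|z\|_2+\|z\|_4+\|Du\|_2+\|(n,w)\|_{L^2(r\le t/2)}\lesssim t^{-c_0}. \tag{4.4}$$
Fix a Strichartz pair $(p,q)$ with $0<\epsilon:=1/2-1/p\ll c_0$. Assume that
$$\|v\|_{L^4}+\|v\|_{L^pL^q}\le B\quad\text{on }[T_0,T_1],$$
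where $T_0$ is large in terms of $B$. We work on $J\cap[T_0,T_1]$, with constants depending on $B$. There $\|\Pi_0g\|_{L^2L^\infty}\lesssim T^\epsilon$.

*Local energy.* Put $R_0=T^{c_0/10}$, $R_1=T^{1-c_0}$, and
$$\Phi=\sup_{R_0\le R\le4R_1}R^{-1}\iint_{|x|\le R}|\nabla u|^2+n^2+w^2 .$$
The function $z$ is the convolution of $\nabla g$ with a rapidly decaying kernel in $L^{12/7}$. Since $wu$ is locally bounded in $L^{3/2}$ by the local $L^2$ norm of $w$, we get
$$\int\|z\|^2_{L^2\cap L^4(|x|\le R)}\,dt\lesssim R\Phi+T^{-10}\qquad(R_0\le R\le2R_1).$$
We combine this with (4.4) and $|z|^2\lesssim1/r$ to obtain
$$\|z\|_{L^4}^4\lesssim\Phi\log T+T^{-c_0}. \tag{4.5}$$
Now use (2.7), with the weights cut off at $r\sim R_1$. By (4.4), the boundary terms and the cutoff errors are $O(T^{-c_0})$. Thus
$$\Phi\lesssim T^{-c_0}+R_0^{-1/2}\Phi^{1/2}(1+\|z\|_{L^4}^2)+R_0^{-1}T^{2\epsilon}+R_0^{-2}\Phi .$$
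It follows that $\Phi+\|z\|_{L^4}\lesssim T^{-c}$. This gives (4.1) on the present interval, since the range $R\ge R_1$ is covered by (4.4).

*The terms containing $w$ in (4.3).* On $r\le R_0$, both $g$ and $\nabla u$ are $O(R_0T^\epsilon)$ in $L^2$, while $w$ is $O(R_0^{1/4}T^{-c_0/2})$ in $L^4L^2$. After applying $\Pi$, this part of the source is $O(T^{-c})$ in $L^{4/3}$.

Consider next an annulus $r\sim R$ with $R_0\le R\ll T$. There $\iint|\psi_r|^2+R^{-2}\sigma\lesssim R$. Lemma 2.1 then gives $\|\sigma_r\|_{L^2}\lesssim1$ on the whole time interval, so that $\|L_\pm a_\pm\|_{L^2}\lesssim R^{-1/2}$. By (2.12),
$$\|wh\|_{L^2(dr\,dt)}\lesssim R^{-1/2}T^{-c} \tag{4.6}$$
whenever $S_\pm(h)\lesssim1$ on time intervals of length $R$.

By Lemma 2.2(1), this applies to the part $\psi_{\rm lo}$ of the localized $\psi$ with frequencies $|\xi|\le1/4$. The remaining part satisfies $\|\psi_{\rm hi}\|_{L^2}\lesssim R^{1/2}$.

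It also applies to $r^{1/2}h$ and $r^{1/2}h_r$ when $h=\Pi e^{it\Delta}h_0$, with $h_0$ radial and $\|h_0\|_2=1$. Indeed, the restriction of $h$ to a line has spectrum in $[-1/8,1/8]$. Local smoothing gives in addition $\|\nabla h\|_{L^2(|x|\lesssim R)}\lesssim R^{1/2}$.

Therefore, on the annulus,
$$\iint|w|\big(|\nabla(\zeta u)||h|+|u||\nabla h|\big)\,dx\,dt\lesssim T^{-c}.$$
Each estimate just used is linear in one of $\nabla(\zeta u)$, $w\psi_{\rm lo}$, $\psi_{\rm hi}$, measured in $L^2$. The Christ–Kiselev lemma [4] thus bounds the corresponding retarded integrals in $L^4\cap L^pL^q\cap L^\infty L^2$.

*Conclusion.* Let $\mathcal I$ be the Duhamel integral from $T_0$ of $\Pi$ applied to the right hand side of (4.3). Summing over dyadic $R$ and $T$, we find that $\mathcal I=O(T_0^{-c})$ in these norms. By (4.2) and (4.5), $v-\mathcal I$ solves the focusing cubic Schrödinger equation with an error $O(T_0^{-c})$ in $L^{4/3}$.

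Radial solutions of that equation with mass at most $\|u\|_2^2<\|Q\|_2^2$ have uniformly bounded $L^4$ norm [15], [23]. By the stability lemma stated in [15], an approximate solution with bounded $L^4$ norm and sufficiently small $L^{4/3}$ error is close in $L^4$ to the exact solution with the same data. With Strichartz's inequality, this improves the assumed bound if $B$ was chosen large enough. Hence we may take $T_1=\infty$, and $v$ scatters in $L^2$.

Finally, (2.4) and (4.4) give $|\Theta|\lesssim t^{-c}$ for $1\le r\le t/2$, while the mass in $r\le1$ tends to zero. Thus the phase $\Theta$ can be removed. ∎

## 5. The mass carried by the front

We begin Step 3 by representing $m_0$ by a solution of a linear equation. In this section we use the coordinates $(t,s)$ with $s=r-t$, and we put $\Psi=e^{-i(r/2-t/4)}\psi$. Then
$$i\Psi_t+\Psi_{ss}=(V_++V_--1/4r^2)\Psi .$$
By Fubini's theorem we can fix $\gamma\in(1/16,1/8)$ such that
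$$\sum_kk^{-3/2}\sum_\pm\int_{2^k}^{2^{k+1}}(|\Psi|^2+|\Psi_s|^2)(t,\pm\gamma t)\,dt<\infty . \tag{5.1}$$
Let $\mathcal C=\{|s|\le\gamma t\}$, and write $g^\dagger(t,s)=g(\max(t,|s|/\gamma),s)$. Let $k_0(y)$ be smooth, supported in $|y|\le2\gamma$, and equal to $(1+y)^{-1/2}$ for $|y|\le\gamma$. Define
$$\mathcal V=t^{-1/2}k_0(s/t)\,a_+^\dagger,\qquad H(t)=-\partial_s^2+\mathcal V .$$
Then $\mathcal V=V_+$ in $\mathcal C$. By (2.11), $\mathcal V$ has size $O(1)$ on $J$, and
$$\|\mathcal V\|_{L^\infty(J,L^2)}+\|\mathcal V_t\|_{L^1(J,L^2)}\lesssim T^{-1/2}. \tag{5.2}$$
We take $t\ge T_0$, with $T_0$ so large that $H\ge-1/2$.

**Lemma 5.1.** *There is a solution of $i\varphi_t=H\varphi$ with $\|\varphi\|_2^2=m_0$ and $\|\varphi_{ss}\|_2\lesssim t^{-2/3}$, such that*
$$\lim_{\varepsilon\to0}\limsup_{t\to\infty}\|\Psi-\varphi\|_{L^2(|s|\le\varepsilon t)}=0,\qquad\|\varphi\|_{L^2(|s|\ge\varepsilon t)}\to0\quad\text{for all }\varepsilon>0. \tag{5.3}$$
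*Moreover*
$$\|V_-\varphi\|_{L^2(\mathcal C\cap\{t\in J\})}\lesssim T^{-1/2-c},\qquad\int_{T_0}^\infty(|\varphi|^2+|\varphi_s|^2)(t,\pm\gamma t)\,dt<\infty. \tag{5.4}$$

**Proof.** We use the asymptotic energy, as in [6]. Let $\mathcal U(t)$ be the propagator of $H$. By (5.2), $\mathcal U^*(H+1)^{-1}\mathcal U$ converges in norm. Let $\mathcal P$ be the spectral projection of the limit onto the point 1.

Let $G\in C_c^\infty(-1/4,1/4)$ equal 1 near 0. The resolvent identity and the Helffer–Sjöstrand formula give
$$\|G(H)-G(-\partial_s^2)\|_{L^2\to H^1}\lesssim t^{-1/2},\qquad\|\partial_tG(H)\|\lesssim\|\mathcal V_t\|_2 .$$
With Lemma 2.2(1), the first estimate gives $S_-(G(H)\mathcal Ug)\lesssim\|g\|_2$ on $J$.

Let $\Psi_c=\zeta(s/t)\Psi$ be a cutoff of $\Psi$ inside $\mathcal C$. There $V_-$ has size $O(T^{-c})$, by (3.6) and (2.12). The other errors in the equation for $\Psi_c$ are $O(T^{-c})$ in $L^1L^2$. By duality, $\mathcal U^*G(H)\Psi_c$ converges in norm to some $\Psi_\infty$. We set $\varphi=\mathcal U\mathcal P\Psi_\infty$. The spectral theorem gives
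$$\lim_{\varepsilon\to0}\lim_{t\to\infty}\|G(H/\varepsilon^2)\Psi_c-\varphi\|_2=0 .$$
By (3.6), we may replace $H$ here by $s^2/4t^2$. This proves (5.3) and $\|\varphi\|_2^2=m_0$.

Let $\varphi_k$ be the solution equal to $(H+1)^{-1}\varphi$ at time $k$. Then $\varphi_k\to\varphi$ and $\|H\varphi_k(k)\|_2\to0$. We also have
$$|\partial_t\|H\varphi_k\|_2|\le\|\mathcal V_t\|_2\|\varphi_k\|_\infty .$$
It follows that $\|\varphi_{ss}(t)\|_2\lesssim t^{-1/2}\sup_{t'\ge t}\|\varphi(t')\|_\infty$. Since $\|\varphi\|_\infty\lesssim\|\varphi_{ss}\|_2^{1/4}$, we obtain the bound $t^{-2/3}$.

Consider finally the lines $s=s_0+\beta t$, with $\beta\ne0$ fixed. The mass flux through such a line gives
$$\int|\varphi|^2dt\lesssim1+\int|\varphi_s|^2dt . \tag{5.5}$$
On $J$ this is $O(1)$ uniformly in $s_0$, because $\|\varphi_s\|^2_\infty\lesssim1/t$. Splitting $\varphi$ at frequency $\lambda$ then gives $\int_J|\varphi_s|^2dt\lesssim\lambda^2+T^{-1/3}/\lambda$, which is $O(T^{-c})$ for a suitable $\lambda$. Now (5.4) follows from (2.12) with $\beta=-2$, and from (5.5) with $\beta=\pm\gamma$. ∎

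We put $p=|\varphi|^2$ and $K(t)=\|\varphi_s\|_2^2$. Then
$$K\lesssim t^{-2/3},\qquad\|\varphi\|_\infty+\|p\|_2\lesssim K^{1/4},\qquad\|p_s\|_2\lesssim K^{3/4}.$$
We shall use the envelope
$$E(t)=\int_{T_0}^\infty\min\Big(\Big(\frac t{t'}\Big)^{1/8},\frac t{t'}\Big)\Big(t'^{1/4}+\int_{T_0}^{t'}K(\tau)^{1/4}\frac{d\tau}{\tau^{1/2}}\Big)\frac{dt'}{t'} .$$
The function $E/t^{1/8}$ is nondecreasing and $E/t$ is nonincreasing. Up to a constant, $E(t)$ dominates the last parenthesis evaluated at $t'=t$.

## 6. The long wave part of the sound field

In this section we show that $f_\pm$ are generated by $\varphi$ alone, up to an error $o(E)$. We need to bound a solution on one ray by its average over nearby rays. We use $s$ as the evolution variable, in the spirit of [2].

**Lemma 6.1.** *There is $c_1>0$ with the following property. Let $N\ge|I|^{-1/2}$ and $\Sigma=2I\times[-1/N,1/N]$. Let $q$ be real, with*
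$$\int\sup_tq^2\,ds\le c_1N,\qquad\|q_t\|_{L^\infty_tL^1_s}\le N^2 .$$
*Suppose that on $\Sigma$*
$$\chi_s=q\chi+y+F_1,\qquad y_s=-qy-i\chi_t-q^2\chi+F_2+F_3 .$$
*Then, for $1<\alpha\le2$,*
$$\|\chi(\cdot,0)\|_{L^2(I)}\lesssim N^{1/2}\|\chi\|_{L^2(\Sigma)}+\|F_1\|_{L^1_sL^2_t}+N^{-1}\|F_2\|_{L^1_sL^2_t}+N^{2/\alpha-2}\|F_3\|_{L^1_sL^\alpha_t}.$$

**Proof.** Let $\zeta$ be a cutoff to $2I\times\{|s|\le c_1/N\}$, and replace $(\chi,y)$ by $(\zeta\chi,\zeta y-\zeta_s\chi)$. This adds $2\zeta_s\chi$ to $\zeta F_1$, and $(i\zeta_t-\zeta_{ss}-2q\zeta_s)\chi-\zeta_sF_1$ to $\zeta F_2$. These terms are controlled by the right hand side. We may thus assume that $\chi$ and $y$ have compact support. We extend $q$ to all times, constant in $t$ on each side of $2I$.

Let $\Xi=(-i\partial_t+iN^2)^{1/2}$, so that $\operatorname{Re}\Xi\ge0$. The kernel of $\Xi^{-1}$, and $t$ times the kernel of $\Xi$, are $O(|t|^{-1/2}e^{-N^2|t|})$. Hence
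$$\|\Xi^{-1}\|_{L^\alpha\to L^2}\lesssim N^{2/\alpha-2},\qquad\|[\Xi,h]\|_{L^2\to L^2}\lesssim\|h_t\|_\infty/N .$$
Put $h=\exp\int_0^sq$ and $z=h^{-1}\Xi^{-1}hy$. We have $h\sim1$ and $|h_t|\lesssim N^2$. Therefore $h^{-1}\Xi h$ and $h^{-1}\Xi^{-1}h(-i\partial_t)$ both equal $\Xi+O(N)$ on $L^2_t$. It follows that
$$\|(\partial_s\mp\Xi)(\chi\pm z)\|_{L^2_t}\lesssim\sup_t\big(N+|q|+q^2/N\big)\|(\chi,z)\|_{L^2_t}+\|F_1\|_{L^2_t}+\|\Xi^{-1}h(F_2+F_3)\|_{L^2_t}.$$
We integrate the equation for $\chi+z$ from the right and that for $\chi-z$ from the left. The coefficient has integral $O(c_1^{1/2})$ in $s$, so the first term is absorbed. ∎

For dyadic $T$, we cover $J\times\{T^{1/2}\le r\le T^{8/7}\}$ by squares $B$ with bounded overlap. Their sides are dyadic numbers $R$ comparable to, and at most, $\min(r,T)/100$. Let $I$ be the time interval of $B$, and let $B'=10B$.

Fix a sign and use the coordinate $s=r\mp t$. Suppose that
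$$RN\ge C\Big(R^{1/2}+\|f_\pm\|^2_{L^\infty L^2(B')}+R^{-1}\Big\|\int1_{B'}\sigma\,dt\Big\|^2_{L^2_s}\Big) \tag{6.1}$$
with $C$ large. Suppose also that $\|V_\mp g\|_{L^2(B')}\le\beta R^{-1/2}S_\mp(g)$ for all $g$, with $T^{-1}\le\beta\lesssim1$.

**Lemma 6.2.** *Let $\Sigma$ be the strip of Lemma 6.1 centred on a ray which meets $B$. Let $\chi=O(1)$ solve $i\chi_t+\chi_{ss}=(n-1/4r^2)\chi+e$ in $\Sigma$. Then, on that ray,*
$$\int_I|\chi|^2dt\lesssim N\iint_\Sigma|\chi|^2+T^{0+}\beta\Big(1+N\iint_\Sigma|\chi_s|^2\Big)+N^{-3}\|e\|_{L^2(\Sigma)}^2 . \tag{6.2}$$

**Proof.** We take the sign $+$, the other case being symmetric, and translate the ray to $s=0$. Let $t_0$ be the initial time of $2I$, and put
$$q=r^{-1/2}\Big(f_+(t_0,s)-\frac12\int_{t_0}^t\sigma r^{-1/2}dt'\Big).$$
Then $q_t=-(\sigma+q)/2r$. By (6.1), $q$ satisfies the hypotheses of Lemma 6.1.

From (2.3) we have
$$a_-=-\tfrac12L_+f_-+f_+/4r-\sigma/4r^{1/2}.$$
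With (2.4), this gives $\int a_-r^{-1}dt=O(R^{-1/2})$ along $+$ rays. Comparing with (2.2), we obtain $V_+=q_s+O(1/R)$.

We remove $V_-$ by a change of gauge. Define $\theta$ by $\theta_s=V_-/2$ and $\theta_t(t,0)=V_-(t,0)$. Since
$$L_-V_-=\rho_r/2+(a_--a_+)/2r^{3/2},$$
we have $\theta_t=V_-+O(1/R)$. The pair formed by $e^{i\theta}\chi$ and $y=e^{i\theta}(\chi_s-q\chi)$ therefore satisfies the system of Lemma 6.1, with
$$|F_1|\le|V_-\chi|,\qquad|F_2|\lesssim|\chi|/R+|e|,\qquad|F_3|\le|V_-y| .$$
Taking $g=1_\Sigma$ gives $\|V_-\|_{L^2(\Sigma)}\lesssim\beta(RN)^{-1/2}$. Since $V_-$ is polynomially bounded, the time exponent here can be raised slightly above 2 at the cost of a factor $T^{0+}$. Finally,
$$\|y\|_{L^2}\lesssim\|\chi_s\|_{L^2}+(RN)^{1/2},\qquad(RN)^{-1}\le N .$$
Lemma 6.1 with $\alpha$ close to 1 now gives (6.2). ∎

In the coordinates of Section 5, define
$$f_\varphi(t,s)=-\frac12\int_{T_0}^t1_{\mathcal C}\,p\,r^{-1/2}dt' .$$

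**Proposition 6.1.** *We have*
$$\Big\|\sup_{t\in J}|f_+-f_\varphi|\Big\|_{L^2(|s|\le T/2)}=o(E(T)). \tag{6.3}$$
*If $m_0=0$, then also*
$$\int_J\sigma(t,s)\,dt\lesssim T^{1/2}\qquad\text{for }|s|\le T^{1/2}. \tag{6.4}$$

**Proof.** Put $\sigma_+=\sigma-1_{\mathcal C}p$ and $\sigma_-=\sigma$. Let $A_\pm^B(s)$ be the integral of $1_B|\sigma_\pm|$ along the $\pm$ ray. Define
$$\mathcal A(T)=\sum_\pm\sum_RR^{-1/2}\Big(\sum_{B\text{ of side }R}\|A_\pm^B\|_2^2\Big)^{1/2},\qquad Y(T)=\sum_{T'\le T}\mathcal A(T'),$$
where the last sum is dyadic. Since $\sigma_\pm$ are bounded in $L^1\cap L^\infty$, we have $Y(T)\lesssim T$.

The pair $F=(f_+-f_\varphi,f_-)-f^0$ solves the unitary system of (2.3) with the sources
$$-\sigma_+/2r^{1/2},\qquad-\sigma_-/2r^{1/2}-f_\varphi/2r .$$
We test these sources on $J$ against a homogeneous solution $\tilde f$ of norm 1.

- By (2.8), $\sum_B\|\tilde f_\pm^*\|_2^2\lesssim1$ for each $R$. The squares therefore contribute $O(\mathcal A(T))$.
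- The region $r\lesssim T^{1/2}$ contributes $O(T^{1/4}\|\rho\|_{L^2(J\times\mathbb R^2)})=o(T^{1/4})$.
- In $r\gtrsim T^{8/7}$ we have $\|\psi\|_2\lesssim T^{-1/7}$ and $\|\sigma\|_2\lesssim T^{-3/14}$. This region contributes $O(T^{3/14})$.
- Since $\|\sup_{t\in J}|f_\varphi|\|_{L^1_s}\lesssim T^{1/2}$, the term $f_\varphi/2r$ contributes $O(1)$.

Thus $\|F(t)\|_2\lesssim Y(T)+o(T^{1/4})$ on $J$. Consequently (6.1) holds with
$$RN=C\,(Y(2T)+E(T))^2 .$$
Any part of $B'$ not covered by squares contributes $O(T^{1/2})$ to (6.1), by the same direct bounds. We claim that
$$\mathcal A(T)=o(1)\,(Y(2T)+E(T)). \tag{6.5}$$
Fix a small $\varepsilon>0$.

*Rays away from the front.* Consider the $-$ rays, and the $+$ rays with $|s|\ge\varepsilon T$. By (5.3), the contribution of $p$ on these rays is $o(E)$. For $\sigma$ we apply Lemma 6.2 to the Galilean transform $\chi$ of $\psi$.

On $\Sigma$, the function $r/t\mp1$ has a fixed sign, and its modulus is comparable to a number $\nu$ with $\varepsilon\lesssim\nu\lesssim T^{1/7}$. Put
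$$d(s)=N\iint_\Sigma|(\partial_r-ir/2t)\psi|^2 .$$
Conservation of mass across $\Sigma$ gives $N\nu\iint_\Sigma\sigma\lesssim1+d/\nu$. It follows that $N\iint_\Sigma|\chi_s|^2\lesssim\nu+d$. By (6.2),
$$\int_I\sigma\,dt\lesssim_\varepsilon b+T^{0+}d(s),\qquad b=1+T^{0+}\beta(1+\nu).$$
By (4.1) and (3.6), $\sum_B\|d\|_2^2\lesssim NR^2T^{-c}$. Since $\iint\sigma\lesssim T$, the squares of side $R$ contribute at most a constant times
$$(T\sup b/R)^{1/2}+T^{-c}(RN)^{1/2}.$$
The second term is acceptable. For the first there are three ranges.

- If $R\ge T^{9/10}$, it is $O(T^{1/8})$.
- If $R\le T^{9/10}$, then $\nu\sim1$, and $\beta\lesssim T^{-c}$ by (2.12) and (4.1). Thus $b\lesssim1$, and the sides $R\ge\lambda T^{1/2}$ contribute $O(\lambda^{-1/2}T^{1/4})$ in total.
- If $R\le\lambda T^{1/2}$, we use Cauchy–Schwarz instead of (6.2). The contribution is $O(R^{1/2}\|\rho\|_{L^2(J\times\mathbb R^2)})$, which is $o(T^{1/4})$ for fixed $\lambda$.

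Letting $\lambda\to\infty$, we see that these rays satisfy (6.5).

*Rays in the front.* For the $+$ rays with $|s|\le\varepsilon T$, we have $R\sim T$ and $\beta\lesssim T^{-c}$. Let $\chi=\Psi-\varphi$. By (5.3), its local $L^2$ norm is eventually at most $\eta$, where $\eta\to0$ as $\varepsilon\to0$. We apply Lemma 6.2 with $e=(V_--1/4r^2)\varphi$ and use (5.4). This gives
$$\int_I|\chi|^2dt\lesssim(\eta^2+T^{-c})\,TN. \tag{6.6}$$
Hence $\|\int_I|\chi|^2dt\|_2\lesssim\eta TN^{1/2}$. Also $\|\chi\varphi\|_2\lesssim\eta K^{1/4}$. These rays therefore contribute $O(\eta(Y(2T)+E(T)))$, which proves (6.5).

For $\vartheta>0$, the supremum of $Y(T)/(E(T)+\vartheta T)$ is finite. Summing (6.5) and using the growth properties of $E$, we bound this supremum independently of $\vartheta$. Thus $Y\lesssim E$, and then (6.5) gives $Y=o(E)$.

Now (6.3) follows by integrating $L_+(f_+-f_\varphi)=f_-/2r-\sigma_+/2r^{1/2}$. If $m_0=0$, then $\varphi=0$ and $E(T)\sim T^{1/4}$, so (6.6) gives (6.4). ∎

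## 7. Absence of trapping

We now complete Step 3. The next lemma is the source of the constant $4\pi$. The Hilbert–Schmidt norm in its proof also appears, for a different purpose, in [16].

**Lemma 7.1.** *Let $\varphi\in C([T_0,T],H^1(\mathbb R))$ with $\|\varphi\|_2^2\le m$. Put $p=|\varphi|^2$, $K=\|\varphi_s\|_2^2$, and*
$$g=-\frac12\int_{T_0}^tp\,t'^{-1/2}dt',\qquad P(t)=\frac1{2t^{1/2}}\int g\,p_s\,ds .$$
*Then*
$$\Big|\int_{T_0}^TP\,dt\Big|\le\frac m2\int_{T_0}^TK\,dt . \tag{7.1}$$

**Proof.** With $\tau=t^{1/2}$ we have $g_\tau=-p$ and $\int P\,dt=\iint g_sg_\tau\,ds\,d\tau$.

For each $k$, the plane curve $\tau\mapsto\hat g(\tau,k)=\int e^{-iks}g\,ds$ starts at 0 and has length $L(k)=\int|\hat p|\,d\tau$. The isoperimetric inequality, applied to this curve and its reflection in its chord, gives $|\operatorname{Im}\int\bar{\hat g}\,d\hat g|\le L^2/\pi$. By Plancherel's theorem,
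$$\Big|\int P\,dt\Big|\le\frac1{2\pi^2}\int|k|L(k)^2dk . \tag{7.2}$$

Let $\omega=|k|L\,1_{|k|\le k_1}$ and $X=\int\omega L\,dk=\int\omega^2|k|^{-1}dk$. We may assume $X>0$. For each $\tau$, choose a real function $b$ with $|\hat b|=\omega$ and $\int bp\,ds=(2\pi)^{-1}\int\omega|\hat p|\,dk$. The Hilbert–Schmidt norm $h(\kappa)$ of $(\kappa^2-\partial_s^2)^{-1/2}\,b\,(\kappa^2-\partial_s^2)^{-1/2}$ does not depend on $\tau$, and
$$h(\kappa)^2=\frac1{2\pi\kappa}\int\frac{\omega^2\,dk}{k^2+4\kappa^2},\qquad\int_0^\infty\kappa h^2d\kappa=\frac X8 .$$
For every $\kappa>0$ we have $\int bp\le h(\kappa)(K+\kappa^2m)$.

The function $h$ decreases from $\infty$ to 0. Given $\lambda>0$, we can therefore define $\kappa(\tau)$ by $h(\kappa)=\lambda\tau$. Integrating in $\tau$, we obtain
$$\frac X{2\pi}\le\lambda\int\tau K\,d\tau+\frac m\lambda\int_0^\infty\kappa h^2d\kappa=\lambda\int\tau K\,d\tau+\frac{mX}{8\lambda}.$$
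Optimizing in $\lambda$ gives $X\le2\pi^2m\int\tau K\,d\tau=\pi^2m\int K\,dt$. We let $k_1\to\infty$ and use (7.2). ∎

**Proposition 7.1.** $m_0=0$.

**Proof.** Let $g$ and $P$ be defined from the function $\varphi$ of Lemma 5.1. Put
$$\mathcal K=K+E^4/t^2\gtrsim1/t,\qquad\mu(t)=\min(1,(T/t)^{1/2}).$$
Young's convolution inequality in the variable $\log t$ gives
$$\int_{T_0}^\infty\mu\mathcal K\,dt\lesssim\int_{T_0}^\infty\mu K\,dt+\log T<\infty . \tag{7.3}$$

*The energy of $\varphi$.* By (2.3) and (2.4), on $|s|\le2\gamma t$,
$$a_+^\dagger=\partial_sf_+^\dagger+O(t^{-3/4})+O(t^{-1/2}\sigma^\dagger1_{|s|>\gamma t}).$$
By (6.3) and (5.3), we have $\|f_+^\dagger-g\|_{L^2(|s|\le2\gamma t)}=o(E)$, and $\|g\|_{L^2(|s|\ge\varepsilon t)}=o(E)$ for every $\varepsilon>0$. We integrate by parts and use (5.1), $\|p\|_\infty\lesssim t^{-1/3}$ and $t^{-1/2}EK^{3/4}\lesssim\mathcal K$. For any smooth $k$ supported in $[-2\gamma,2\gamma]$, this gives
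$$t^{-1/2}\int k(s/t)\,a_+^\dagger\,p\,ds=-2k(0)P+o(\mathcal K).$$
The energy $\mathcal H=\langle H\varphi,\varphi\rangle$ has derivative $\int\mathcal V_tp$. Therefore
$$\mathcal H=K-2P+o(\mathcal K),\qquad t\mathcal H'=P+o(\mathcal K)+\mathcal R, \tag{7.4}$$
where, by (2.2),
$$\mathcal R=\frac t2\int_{|s|\le\gamma t}\Big(\frac{V_-}r-\rho_s\Big)p\,ds .$$

*The remainder.* We claim that
$$\int\mu\mathcal R\,dt=o(\log T). \tag{7.5}$$
The term containing $V_-$ is integrable, by (5.4). In the other term we write
$$2\rho_sp=\partial_s(\rho p)-r^{-2}\sigma p-r^{-1}(\sigma p_s-p\sigma_s).$$
The first two terms give integrable contributions, by (5.1) and $\|p\|_\infty\lesssim t^{-1/3}$.

The last term is nearly a Jacobian, a structure suggested by the integrable system of [25]. Put
$$Z=\int_{-\gamma t}^s\varphi\bar\Psi\,ds',\qquad\mathcal W=\varphi_s\bar\Psi-\varphi\bar\Psi_s .$$
In $\mathcal C$ we have $Z_t=i\mathcal W+O(b)$, where
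$$b(t)=\|(V_--1/4r^2)\varphi\|_{L^2(|s|\le\gamma t)}+\sum_\pm(|\varphi|+|\varphi_s|)(|\Psi|+|\Psi_s|)(t,\pm\gamma t).$$
By (5.1) and (5.4), $\int\mu b\,dt\lesssim(\log T)^{3/4}$. Moreover
$$\sigma p_s-p\sigma_s=2\operatorname{Re}\bar Z_s\mathcal W=\partial_s\operatorname{Im}\bar ZZ_t-\partial_t\operatorname{Im}\bar ZZ_s+O(b|Z_s|).$$
We multiply this by $\mu t/r$ and integrate by parts over $\mathcal C$. We have $|Z|+\int|Z_s|\,ds\lesssim1$. By (5.3) and (3.6), we also have
$$\int\big(|s/t||Z_s|+|\mathcal W|\big)\,ds=o(1).$$
The integral is therefore $O(1)+O(\int\mu b\,dt)+\int\mu\,o(1/t)\,dt$, which proves (7.5).

*Conclusion.* Since $\mathcal H=O(t^{-2/3})$, the function $t\mu\mathcal H$ tends to zero at infinity. We have $(t\mu)'=1$ for $t<T$ and $(t\mu)'=\mu/2$ for $t>T$. Integrating $(t\mu\mathcal H)'$ and using (7.4) and (7.5), we obtain
$$\int_{T_0}^T(K-P)\,dt+\frac12\int_T^\infty\mu K\,dt=o(\log T)+\int_{T_0}^\infty\mu\,o(\mathcal K)\,dt .$$
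By Lemma 7.1 and $m_0<2$, the left hand side is at least $c\int\mu K\,dt$. With (7.3), this gives
$$\int_{T_0}^TK\,dt=o(\log T). \tag{7.6}$$

Suppose that $m_0>0$. The mass current of $\varphi$ has $L^1$ norm $O(K^{1/2})$. Hence at time $t$ at least half of the mass lies in $|s|\le\ell(t)$, where
$$\ell(t)=C\Big(1+\int_{T_0}^tK^{1/2}dt'\Big).$$
Since $\|p\|_\infty\lesssim K^{1/2}$, we get $\ell K^{1/2}\gtrsim1$. By the Cauchy–Schwarz and Hardy inequalities,
$$\log(T/T_0)\lesssim\int_{T_0}^T\frac\ell t\,K^{1/2}dt\lesssim1+\int_{T_0}^TK\,dt .$$
This contradicts (7.6). ∎

## 8. Scattering in the energy space

We can now perform Step 4 and finish the proof.

**Proof of Proposition 1.1.** By Propositions 4.1 and 7.1, $U(t)$ converges in $L^2$. By tightness, so does $yU(t)$. Since $Du\to0$, it follows that $e^{-it\Delta}u(t)$ converges in $H^1$.

We turn to the wave field. For a radial free wave, $a_-\to0$ and $a_+(t,t+\cdot)$ converges in $L^2(\mathbb R)$. Every real function in $L^2(\mathbb R)$ occurs as such a limit. This is the translation representation of [17]. By (3.6), it therefore suffices to prove that, in the coordinates $(t,s)$,
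$$\|a_+(t)-a_+(T)\|_{L^2_s}\lesssim T^{-c}\qquad(t\in J), \tag{8.1}$$
where $a_+$ is extended by zero to $s<-t$.

Let $\delta$ be a sufficiently small negative power of $T$. By (3.6), $a_+$ is $O(T^{-c})$ in $L^2(|s|\ge\delta T)$. Let $\chi=\zeta(s/\delta t)\Psi$, where the bump function $\zeta$ equals 1 on $[-1,1]$. On $J$, $\chi$ solves (2.9), with $V$ equal to $n-1/4r^2$ on its support, and
$$\|\chi_s\|_2+\|e\|_{L^1L^2}\lesssim T^{-c}.$$
By Proposition 7.1, $\|\chi\|_2=o(1)$.

*The region $|s|\ge T^{2/5}$.* Let $\omega$ be a monotone weight equal to 0 for $\pm s\le S/2$ and to 1 for $\pm s\ge S$. For $S\gtrsim T^{2/5}$, the weighted form of Lemma 2.1 and (2.11) give
$$\|\omega\,\partial_s|\chi|^2\|_{L^2}\le o(1)\sup_J\|\omega a_+\|_2+CT^{-c}.$$
By (2.2) it follows that
$$\sup_J\|\omega a_+\|_2\le(1+o(1))\|\omega a_+(T)\|_2+CT^{-c}.$$
We fix $S$ and iterate this estimate from $T=S$ to $T\sim S^{5/2}$. At the initial time, $\|\omega a_+\|_2\lesssim S^{-c}$ by (3.6). The total amplification is $S^{o(1)}$. Hence $\|a_+(t)\|_{L^2(|s|\ge T^{2/5})}\lesssim T^{-c}$ on $J$.

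*The region $|s|\le T^{2/5}$.* For $t\in J$, let $A(s)=\int_T^t\sigma\,dt'$. We integrate the second equation of (2.10), for $\chi$, over $[T,t]\times(-\infty,s]$. Using (2.11), we obtain
$$A''\ge-C-2\int_J|V|\sigma\,dt'\qquad(|s|\le\delta T).$$
We multiply by $A$ times a cutoff at scale $T^{2/5}$ and integrate by parts. By (6.4) and (2.11),
$$\|A'\|^2_{L^2(|s|\le T^{2/5})}\lesssim T^{9/10}+T^{1/2}\|V\|_{L^2}\|\sigma\|_{L^2}+T^{3/5}\lesssim T^{9/10}.$$
This bound is uniform in $t\in J$. After an integration by parts in time, the contribution of $r^{-1/2}\sigma_s$ to (2.2) is thus $O(T^{-1/20})$. The other terms contribute $O(T^{-c})$, by (3.6). This proves (8.1) and the proposition. ∎
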